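\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{mcor}[main]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{fact}[theorem]{Fact}

\newcommand{\cH}{\mathcal H}
\newcommand{\cU}{\mathcal U}
\newcommand{\cG}{\mathcal G}
\newcommand{\U}{\operatorname{U}}
\newcommand{\Lt}{\mathrm{L}^2}
\newcommand{\hd}{\widehat d}

\begin{document}

\title[Dehn filling for traces]{Dehn filling for traces and dense Kazhdan subgroups of unitary groups of II$_1$ factors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every separable II$_1$ factor is contained in a II$_1$ factor whose unitary group has a dense subgroup with Kazhdan's property (T). This subgroup can be taken to be a quotient of any given countable acylindrically hyperbolic group. The proof rests on a Dehn filling theorem for traces: if $H$ is a torsion-free hyperbolically embedded subgroup of $G$, then every trace on $H$ which vanishes on a certain finite set extends to $G$. We also obtain property (T) factors which are existentially closed in every amalgamated free product over a prescribed existentially closed subfactor.
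\end{abstract}

\maketitle

\section{Introduction and statement of main results}

This paper introduces a new construction of II$_1$ factors with property (T). Its starting point is the work of Ioana and Tan \cite{IT24}, who showed that every bimodule over an existentially closed II$_1$ factor is weakly contained in the trivial bimodule. They observed that a non-Gamma factor with this last property must have property (T), and asked whether one exists \cite[Remarks 1.2 and 1.3]{IT24}. More broadly, they asked how much of existential closedness is compatible with the absence of property Gamma.

These questions call for flexible sources of property (T) factors. Chifan, Drimbe and Ioana \cite{CDI22} proved that every separable II$_1$ factor embeds into a II$_1$ factor generated by a representation of a Kazhdan group. Their factors are cocycle crossed products $P^B\rtimes B$, built from the wreath-like products of \cite{CIOS23}. The Kazhdan group normalizes $P^B$, so its closure is a proper subgroup of the unitary group.

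Our first result shows that a Kazhdan group can be dense in the entire unitary group $\U(M)$, for the $\|\cdot\|_2$-topology. Dense Kazhdan subgroups of compact Lie groups are classical, and underlie the work of Margulis and Sullivan on the Banach--Ruziewicz problem \cite{Ma80,Su81}. To our knowledge, no example was known in the unitary group of a II$_1$ factor.

\begin{main}\label{dense}
Let $(G_i)_{i\in I}$ be a countable family of countable acylindrically hyperbolic groups. Let $P$ be a separable II$_1$ factor all of whose corners are singly generated. Then there are a separable II$_1$ factor $M\supset P$ and a countable subgroup $\Gamma<\U(M)$ such that:
\begin{enumerate}
\item $\Gamma$ is dense in $\U(M)$.
\item $\Gamma$ has property (T) and is a quotient of every $G_i$. In particular, $M$ has property (T).
\item The $P$-bimodule $\Lt(M)\ominus\Lt(P)$ is a multiple of the coarse bimodule.
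\end{enumerate}
\end{main}

The assumption on $P$ holds for McDuff factors \cite{GP98}. According to the recent preprint \cite{OAI26} it holds for all separable II$_1$ factors, but we will not use this. Every separable tracial von Neumann algebra $N$ is contained in the McDuff factor $(N*\mathrm L(\mathbb F_2))\overline\otimes R$, so we get the following.

\begin{mcor}\label{cor}
Every separable tracial von Neumann algebra embeds into a II$_1$ factor $M$ with property (T) such that every non-elementary hyperbolic group admits a homomorphism to $\U(M)$ with dense image.
\end{mcor}

This strengthens \cite[Theorem A(1)]{CDI22} from generation of $M$ to density in $\U(M)$. Density implies that the Polish group $\U(M)$ has a finite Kazhdan set. It also implies that $\Gamma$ normalizes no von Neumann subalgebra other than $\mathbb C1$ and $M$. Thus these representations cannot be obtained from the normalizer of the core of a nontrivial crossed product, or from the normalizer of a Cartan subalgebra.

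We obtain them from an extension theorem for traces. The group theoretic Dehn filling theorem \cite{Os07,GM08,DGO17} implies that, if $H$ is hyperbolically embedded in $G$, then every quotient of $H$ in which a certain finite set survives extends to a quotient of $G$. Our second result replaces quotients of $H$ by arbitrary tracial representations.

\begin{main}\label{filling}
Let $H$ be a torsion-free hyperbolically embedded subgroup of a group $G$. Then there is a finite set $\Sigma\subset H\setminus\{1\}$ with the following property. Let $(P,\tau)$ be a tracial von Neumann algebra and $\pi:H\to\U(P)$ a homomorphism with $\tau(\pi(h))=0$ for all $h\in\Sigma$. Then there are a tracial von Neumann algebra $M\supset P$ and a homomorphism $\widetilde\pi:G\to\U(M)$ such that:
\begin{enumerate}
\item $\widetilde\pi$ extends $\pi$, and $M$ is generated by $P$ and $\widetilde\pi(G)$.
\item The $P$-bimodule $\Lt(M)\ominus\Lt(P)$ is a multiple of the coarse bimodule.
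\item For every free ultrafilter $\cU$ on $\mathbb N$, the subalgebras $M$ and $P^{\cU}$ of $M^{\cU}$ are free with amalgamation over $P$.
\end{enumerate}
In particular, every trace on $H$ which vanishes on $\Sigma$ extends to a trace on $G$.
\end{main}

The trace is not required to vanish outside a proper normal subgroup of $H$. Only finitely many of its values are prescribed, which leaves room for $\pi(H)$ to be dense in $\U(P)$.

\begin{remark}
The set $\Sigma$ cannot be omitted. Suppose that $G$ has property (T) and is normally generated by a non-abelian free group $H$, as in Lemma \ref{quotient}. If a trace on $G$ is close enough to $1$ on a large enough finite subset of $H$, then it is close to $1$ on a Kazhdan set. It therefore dominates a positive multiple of the trivial character. Hence II$_1$ factor traces of $H$ that are close to the trivial character do not extend to $G$.
\end{remark}

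To prove Theorem \ref{filling}, we first give $G$ a normal form relative to $H$ which is exact, as in a free product. We do this by perturbing nearest point projections so that a coarse inequality becomes an equality, an idea due to Bestvina, Bromberg, Fujiwara and Sisto \cite{BBFS19}; compare also the separating cosets of \cite{HO13}. The normal form turns $\ell^2(G)$ into a Fock space over $\ell^2(H)$, in which we then substitute $\Lt(P)$ for $\ell^2(H)$.

Our last result returns to the setting of \cite{IT24}. Recall that a separable II$_1$ factor $P$ is \emph{existentially closed} if every separable tracial extension of $P$ embeds into $P^{\cU}$ over $P$. Such factors are McDuff, and every separable II$_1$ factor is contained in one; see \cite{IT24} and the references there.

\begin{main}\label{ec}
Let $P$ be an existentially closed separable II$_1$ factor. Then the property (T) factor $M$ in Theorem \ref{dense} can be chosen so that:
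\begin{enumerate}
\item For every separable tracial von Neumann algebra $N\supset P$, the diagonal embedding of $M$ extends to a trace preserving embedding $M*_PN\to M^{\cU}$.
\item For every separable $P$-bimodule $\mathcal K$, the $M$-bimodule $\Lt(M)\otimes_P\mathcal K\otimes_P\Lt(M)$ is contained in $\Lt(M^{\cU})$, and hence is weakly contained in $\Lt(M)$.
\end{enumerate}
\end{main}

Theorem \ref{ec} covers only the bimodules induced from $P$. We have not been able to decide whether some property (T) factor has all of its bimodules weakly contained in the trivial one, and that question from \cite{IT24} remains open.

\subsection*{Organization of the paper}
Section \ref{prelim} collects facts about unitary groups and hyperbolically embedded subgroups. Section \ref{fock} constructs the normal form and the Fock space. The main results are proved in Section \ref{proofs}.

\section{Preliminaries}\label{prelim}

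Inclusions of tracial von Neumann algebras are unital and trace preserving. The coarse $P$-bimodule is $\Lt(P)\otimes\Lt(P)$. A trace on a group is a normalized, conjugation invariant, positive definite function. A masa is a maximal abelian von Neumann subalgebra.

\subsection{Closed subgroups of unitary groups}

The first lemma adapts a familiar commutator argument from the theory of Lie ideals.

\begin{lemma}\label{lie}
Let $(M,\tau)$ be a separable tracial von Neumann algebra and $\cG<\U(M)$ a closed subgroup containing $\U(A)$, for a masa $A\subset M$. Put
$$\mathfrak g=\{x=x^*\in M\mid e^{itx}\in\cG\text{ for all }t\in\mathbb R\},\qquad Q=\mathfrak g+i\mathfrak g.$$
Then $Q$ is a von Neumann subalgebra normalized by $\cG$, and $\U(Q)\subset\cG$.
\end{lemma}

\begin{proof}
By the Trotter product and commutator formulas, $Q$ is a self-adjoint complex Lie subalgebra of $M$. It contains $A$, is normalized by $\cG$, and is closed under bounded $\|\cdot\|_2$-limits. We claim that, for $x\in M$,
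\begin{equation}\label{crit}
x\in Q\iff pxq\in Q\text{ for all orthogonal projections }p,q\in A.
\end{equation}
If $x\in Q$, then $Q$ contains $[p,[x,q]]=pxq+qxp$ and $[p,pxq+qxp]=pxq-qxp$, hence $pxq$. For the converse, take refining finite partitions of unity $\mathcal P_n$ which generate $A$. Since $A$ is a masa, $\sum_{p\in\mathcal P_n}pxp\to\mathrm E_A(x)$. So $x-\mathrm E_A(x)$ is a bounded limit of the elements $\sum_{p\ne q\in\mathcal P_n}pxq$ of $Q$.

By \eqref{crit}, $Q$ is invariant under left and right multiplication by projections of $A$. If $x,y\in Q$ and $p\perp q$, it follows that $pxyq=[px,yq]\in Q$. Applying \eqref{crit} again gives $xy\in Q$. Thus $Q$ is a von Neumann algebra, and each of its unitaries has the form $e^{ix}$ with $x\in\mathfrak g$.
\end{proof}

We will also use the known fact \cite{Gl98} that $\U(A)$ has a dense cyclic subgroup, for every separable abelian tracial $A$. Indeed, given $w\in\U(A)$ and $\varepsilon>0$, the unitaries having a power at distance less than $\varepsilon$ from $w$ form an open set. This set is dense, by Kronecker's theorem applied to step functions, and Baire's theorem gives the claim.

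\begin{lemma}\label{freedense}
Let $P$ be a separable II$_1$ factor whose corners are singly generated, and let $\Sigma\subset\mathbb F_4\setminus\{1\}$ be finite. Then there is a homomorphism $\pi:\mathbb F_4\to\U(P)$ with dense image such that $\tau\circ\pi$ vanishes on $\Sigma$.
\end{lemma}

\begin{proof}
The matrices $x=\left(\begin{smallmatrix}1&2\\0&1\end{smallmatrix}\right)$ and $y=\left(\begin{smallmatrix}1&0\\2&1\end{smallmatrix}\right)$ freely generate a free group. We realize $\mathbb F_4$ as its subgroup with basis $a=x^3$, $b=y$, $c_1=xyx^{-1}$, $c_2=x^2yx^{-2}$. Let $B$ be a ball for this basis which contains $\Sigma$.

For a large prime $p$, let $\sigma:\mathbb F_4\to\Lambda=\mathrm{PSL}_2(\mathbb Z/p\mathbb Z)$ be the reduction map. Then $\sigma(a),\sigma(b)$ generate $\Lambda$, and the symmetric set $\Delta=\sigma(B\setminus\{1\})$ does not contain $1$. As $\Lambda$ is simple and large, it has no proper subgroup of index at most $|B|$. Let $Y\subset\Lambda$ be maximal with $\Delta Y\cap Y=\emptyset$. Then $Y\cup\Delta Y=\Lambda$, so $|Y|\geq|\Lambda|/|B|$. Therefore $Y^{-1}Y$ generates $\Lambda$.

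Write $P=\mathbb B(\ell^2\Lambda)\otimes P_0$, and let $\lambda:\Lambda\to\U(P)$ be the left regular representation. Let $e\in P$ be the projection corresponding to $\ell^2(Y)$. By assumption, $ePe$ is generated by two masas $A_1,A_2$. Choose $w_i\in\U(A_i)$ generating a dense subgroup of $\U(A_i)$, and define
$$\pi(a)=\lambda(\sigma(a)),\quad\pi(b)=\lambda(\sigma(b)),\quad\pi(c_i)=\lambda(\sigma(c_i))(w_i+1-e).$$

We first compute traces. It suffices to consider a cyclically reduced word $h=s_1\cdots s_n\in B\setminus\{1\}$. There are $z_1,\dots,z_n\in ePe$ with
$$\tau(\pi(h))=\tau\big(\lambda(\sigma(s_1))(1+z_1)\cdots\lambda(\sigma(s_n))(1+z_n)\big).$$
Expand the product. The term containing no $z_j$ has trace $\tau(\lambda(\sigma(h)))=0$. Every other term, read cyclically, contains a factor $e\lambda(\sigma(h'))e$, where $h'$ is a nonempty cyclic subword of $h$. This factor is zero because $\sigma(h')\in\Delta$. Hence $\tau(\pi(h))=0$.

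Let $\cG$ be the closure of $\pi(\mathbb F_4)$. It contains $\lambda(\Lambda)$ and the elements $w_i+1-e$. By Lemma \ref{lie}, applied in $ePe$, it contains $\U(ePe)+1-e$, and so also its conjugates under $\lambda(\Lambda)$. In particular, $\cG$ contains the unitary group of $\ell^\infty(\Lambda)\otimes P_0$, so Lemma \ref{lie} applies to $\cG$. The resulting algebra $Q$ contains $e_{s,t}\otimes P_0$ whenever $s^{-1}t\in Y^{-1}Y$, where $e_{s,t}$ are the matrix units. Thus $Q=P$ and $\cG=\U(P)$.
\end{proof}

\subsection{Hyperbolically embedded subgroups}

Let $H<G$, and let $T\subset G$ be a symmetric set such that $T\cup H$ generates $G$. Let $d$ be the metric of the Cayley graph of $G$ with respect to the disjoint union $T\sqcup H$. An edge labelled by a letter from $H$ is called an \emph{$H$-edge}; it lies in a left coset of $H$.

For $g,g'$ in the same left coset $Y$, let $\hd(g,g')\in[0,\infty]$ be the least length of a path from $g$ to $g'$ which uses no $H$-edge lying in $Y$. This is a metric on each coset, and it is invariant under left translation by $G$. The subgroup $H$ is \emph{hyperbolically embedded} if, for some $T$, the Cayley graph is hyperbolic and $\hd$-balls of finite radius are finite. Hyperbolically embedded families of subgroups are defined in the same way \cite{DGO17}.

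A group is \emph{acylindrically hyperbolic} if and only if it has a proper infinite hyperbolically embedded subgroup \cite{Os16}. Non-elementary hyperbolic groups are examples. We will use two facts about these notions.

\begin{fact}[{\cite[Propositions 4.33 and 4.14]{DGO17}}]\label{polygon}
Let $H$ be hyperbolically embedded in $G$. Then $H\cap gHg^{-1}$ is finite for all $g\notin H$. Moreover, there is $\kappa>0$ with the following property. If an $H$-edge from $g$ to $g'$ is a side of a geodesic $n$-gon, and no other $H$-edge of the polygon lies in $gH$, then $\hd(g,g')\leq\kappa n$.
\end{fact}

\begin{fact}[{\cite[Lemma 4.4 and Proposition 5.3]{Hu16}}]\label{hull}
Let $\{H,A,B\}$ be a hyperbolically embedded family in $G$, with $A$ and $B$ infinite cyclic, and let $t\in G$. Then there is an epimorphism $\gamma:G\to\overline G$, injective on each of $H,A,B$, such that $\{\gamma(H),\gamma(A),\gamma(B)\}$ is hyperbolically embedded in $\overline G$ and $\gamma(t)\in\langle\gamma(A),\gamma(B)\rangle$.
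\end{fact}

The group $\overline G$ in Fact \ref{hull} is obtained by adding one small cancellation relator $ta_1b_1\cdots a_nb_n$ with $a_j\in A$ and $b_j\in B$, as in the proof of \cite[Theorem 7.1]{Hu16}.

\begin{lemma}\label{quotient}
Every countable family of countable acylindrically hyperbolic groups has a common quotient $G$ which has property (T) and is normally generated by a hyperbolically embedded copy of $\mathbb F_4$.
\end{lemma}

\begin{proof}
Add an infinite hyperbolic Kazhdan group to the family. By \cite[Theorem 1.1]{MO19}, the family has a finitely generated acylindrically hyperbolic common quotient $G_0$. It has property (T). Dividing by its maximal finite normal subgroup preserves acylindrical hyperbolicity \cite[Lemma 5.10]{Hu16}, so we may assume that this subgroup is trivial. Then $G_0$ contains a hyperbolically embedded free group $E$ of rank five \cite[Theorem 2.24]{DGO17}, with basis $a_1,\dots,a_4,b$.

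Put $H=\langle a_1,\dots,a_4\rangle$, $A=\langle[a_1,b]\rangle$ and $B=\langle[a_2,b]\rangle$. These form a malnormal family of finitely generated subgroups of $E$, so $E$ is hyperbolic relative to them \cite[Theorem 7.11]{Bo12}. By \cite[Propositions 4.28 and 4.35]{DGO17}, the family is hyperbolically embedded in $E$, and hence in $G_0$.

Apply Fact \ref{hull} successively to the elements of a finite generating set of $G_0$. The resulting quotient $G$ is generated by the images of $A$ and $B$, which lie in the normal closure of the image of $H$. Adding $A\cup B$ to $T$ shows that the image of $H$ alone is hyperbolically embedded.
\end{proof}

\section{A Fock space associated to a hyperbolically embedded subgroup}\label{fock}

Throughout this section, $H$ is a torsion-free hyperbolically embedded subgroup of $G$.

\subsection{The normal form}

\begin{proposition}\label{normal}
There are a finite symmetric set $F\subset H$ containing $1$ and a symmetric set $K\subset G\setminus H$ with the following properties.
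\begin{enumerate}
\item Every $g\in G$ has a unique expression
$$g=h_0k_1h_1\cdots k_nh_n,$$
where $n\geq0$, $k_i\in K$, $h_i\in H$ and $h_1,\dots,h_{n-1}\notin F$. We call $h_0,\dots,h_n$ the \emph{syllables} of $g$.
\item Let $k\in K$. The last syllable of $kg$ belongs to $Fh_n$. If all syllables of $g$ belong to $F^m$, where $m\geq 1$, then all syllables of $kg$ belong to $F^{m+1}$.
\end{enumerate}
\end{proposition}

\begin{proof}
The letters $V,W,X,Y,Z$ denote left cosets of $H$. For $X\neq Y$, put $\rho(X,Y)=1+d(X,Y)$. Since cosets have diameter at most $1$, this defines a $G$-invariant metric on $G/H$. Write
$$[X,Z]=\{Y\mid\rho(X,Y)+\rho(Y,Z)=\rho(X,Z)\}.$$

\emph{Step 1: nearest points.}
For $Y\ne X$, choose a point $p_Y(X)\in Y$ closest to $X$. By Fact \ref{polygon} and torsion-freeness, $G$ acts freely on ordered pairs of distinct cosets, so the choice can be made equivariant. For $Y\notin\{X,Z\}$, let $\delta_Y(X,Z)=\hd(p_Y(X),p_Y(Z))$. Put $\theta=6\kappa$, and say that $Y$ \emph{separates} $(X,Z)$ if $\delta_Y(X,Z)>\theta$. We claim the following.
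\begin{itemize}
\item[(a)] If $Y$ separates $(X,Z)$, then $Y\in[X,Z]$.
\item[(b)] If $Y$ and $Y'$ separate $(X,Z)$, then $Y\in[X,Y']$ or $Y'\in[X,Y]$.
\end{itemize}
Suppose that $Y$ separates $(X,Z)$, and let $\gamma$ be a shortest path from $X$ to $Z$. Form a geodesic polygon with at most six sides from $\gamma$, shortest paths from $p_Y(X)$ to $X$ and from $p_Y(Z)$ to $Z$, and $H$-edges in $X,Y,Z$. The two shortest paths starting in $Y$ contain no $H$-edge lying in $Y$. By Fact \ref{polygon}, $\gamma$ must contain one. Comparing lengths gives (a). If $\gamma$ traverses its edge in $Y$ before its edge in $Y'$, then
$$\rho(X,Z)\geq\rho(X,Y)+\rho(Y,Y')+\rho(Y',Z),$$
which gives (b).

\emph{Step 2: corrected nearest points.}
For $X\ne Z$, we define $q_X(Z)\in X$ by induction on $\rho(X,Z)$. Let $\mathcal A(X,Z)$ be the set of cosets $Y$ which separate $(X,Z)$ and satisfy
\begin{equation}\label{active}
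\hd(p_Y(X),q_Y(Z))>2\theta.
\end{equation}
Here $q_Y(Z)$ is already defined, by (a). By (a) and (b), the set $\mathcal A(X,Z)\cup\{Z\}$ has a unique member $Y_1$ closest to $X$. Put $q_X(Z)=p_X(Y_1)$. This definition is equivariant.

Since $\rho(Y_1,Z)<\rho(X,Z)$, the coset $X$ does not separate $(Y_1,Z)$. Therefore
\begin{equation}\label{close}
\hd(q_X(Z),p_X(Z))\leq\theta.
\end{equation}
It follows that every $Y\notin\{X,Z\}$ satisfying \eqref{active} automatically separates $(X,Z)$.

Let $F=\{h\in H\mid\hd(1,h)\leq6\theta\}$. For $W\notin\{X,Z\}$, define
$$\alpha_W(X,Z)=q_W(X)^{-1}q_W(Z)\in H.$$
Call $W$ a \emph{cut} of $(X,Z)$ if $\alpha_W(X,Z)\notin F$. By \eqref{close}, a cut satisfies $\delta_W(X,Z)>4\theta$. In particular, $(X,Z)$ has finitely many cuts, and they are linearly ordered by their distance from $X$.

\begin{claim}\label{forcing}
If $W$ is a cut of $(X,Z)$, then $q_V(Z)=q_V(W)$ for all $V\in[X,W]\setminus\{W\}$.
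\end{claim}

We prove this by induction on $\rho(V,W)$. By (a), $W$ does not separate $(X,V)$. Hence $\delta_W(V,Z)>3\theta$. So $V\neq Z$, and $W\in\mathcal A(V,Z)$ by \eqref{close}.

Let $\mathcal I=[V,W]\setminus\{V,W\}$, which is a subset of $[X,W]$. By (a), $\mathcal A(V,W)\subset\mathcal I$. By (b), the members of $\mathcal A(V,Z)$ closer to $V$ than $W$ also lie in $\mathcal I$. For $Y\in\mathcal I$, the inductive hypothesis gives $q_Y(Z)=q_Y(W)$. So $Y\in\mathcal A(V,Z)$ if and only if $Y\in\mathcal A(V,W)$. Thus $\mathcal A(V,Z)\cup\{Z\}$ and $\mathcal A(V,W)\cup\{W\}$ have the same member closest to $V$, which proves the claim.

Being a cut is symmetric in $X$ and $Z$. The claim, together with (a) and (b), therefore gives:
\begin{itemize}
\item[(c)] If $W$ is a cut of $(X,Z)$, then $q_X(Z)=q_X(W)$ and $q_Z(X)=q_Z(W)$. The other cuts of $(X,Z)$ are exactly the cuts of $(X,W)$ and those of $(W,Z)$.
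\end{itemize}

\emph{Step 3: proof of (1).}
Define
$$C=\{c\in G\setminus H\mid q_H(cH)=1,\ q_{cH}(H)=c\}.$$
Let $K$ be the set of $c\in C$ such that $(H,cH)$ has no cuts. By equivariance, both sets are symmetric, and each $g\notin H$ has a unique expression $g=hch'$ with $h,h'\in H$ and $c\in C$. It is given by $h=q_H(gH)$ and $hc=q_{gH}(H)$.

Let $c,c'\in C$, $h\in H\setminus F$ and $g=chc'$. For $W=cH$ we have $q_W(H)=c$ and $q_W(gH)=ch$. Hence $W$ is a cut of $(H,gH)$, and $g\in C$ by (c). Conversely, let $g\in C$ and let $W$ be a cut of $(H,gH)$. Put $c=q_W(H)$, $h=\alpha_W(H,gH)$ and $c'=(ch)^{-1}g$. Then $c,c'\in C$, again by (c).

By induction on the number of cuts, every element of $C$ is a product $k_1h_1\cdots h_{n-1}k_n$ with $k_i\in K$ and $h_i\in H\setminus F$. Conversely, every such product $g$ lies in $C$, and the cuts of $(H,gH)$ are, in order, the cosets $W_i=k_1h_1\cdots k_iH$ with $1\leq i<n$. Since $q_{W_i}(H)=k_1h_1\cdots k_i$ and $\alpha_{W_i}(H,gH)=h_i$, the product determines its factors. This proves (1).

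\emph{Step 4: proof of (2).}
The assertion is immediate if $g\in H$ or $g\in k^{-1}H$. Otherwise, the cosets $X=k^{-1}H$, $H$ and $Z=gH$ are distinct. Choose $m\geq1$ with all syllables of $g$ in $F^m$, if there is one; the statement about the last syllable will not use it. Whenever they are defined, we have
$$\alpha_Y(X,H)\in F\qquad\text{and}\qquad\alpha_Y(H,Z)\in F^m.$$
The first holds because $(X,H)$ has no cuts. The second holds because $\alpha_Y(H,Z)$ either lies in $F$ or is a syllable of $g$.

We read off the syllables of $kg$ from the pair $(X,Z)=k^{-1}(H,kgH)$. The last one is $q_Z(X)^{-1}g=\alpha_Z(X,H)h_n\in Fh_n$. The first one is $kq_X(Z)=\alpha_X(H,Z)\in F^m$. Each of the others has the form $\alpha_Y(X,Z)$. This equals $h_0$ if $Y=H$, and equals $\alpha_Y(X,H)\alpha_Y(H,Z)\in F^{m+1}$ if $Y\ne H$.
\end{proof}

Let $G_m$ be the set of elements of $G$ whose syllables all lie in $F^m$; it is symmetric. Let $S$ be the set of elements whose last syllable is $1$, and put $S_m=S\cap G_m$. Thus $S=\{1\}\cup HC$ is a transversal for $G/H$, where $C$ is the set of normal forms $k_1h_1\cdots k_n$. For $k\in K$ and $x\in S$, Proposition \ref{normal}(2) lets us write
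\begin{equation}\label{cocycle}
kx=(k\cdot x)f(k,x),\qquad k\cdot x\in S,\quad f(k,x)\in F.
\end{equation}
If $x\in S_m$, then $k\cdot x\in S_{m+1}$.

\subsection{The Fock space}\label{space}

Put $\Sigma=F^{10}\setminus\{1\}$. Fix a tracial von Neumann algebra $(P,\tau)$ and a homomorphism $\pi:H\to\U(P)$ such that $\tau\circ\pi$ vanishes on $\Sigma$. The vectors $\pi(h)\in\Lt(P)$, for $h\in F^5$, are then orthonormal. Let $E_m=\operatorname{span}\pi(F^m)$ and $D=\Lt(P)\ominus E_1$. Define
$$\cH=\Lt(P)\oplus\bigoplus_{n\geq1}\Lt(P)\otimes\ell^2(K)\otimes\big(D\otimes\ell^2(K)\big)^{\otimes(n-1)}\otimes\Lt(P).$$
We write elementary tensors as words $\xi_0k_1\xi_1\cdots k_n\xi_n$ with $k_i\in K$, and call the $\xi_i$ their syllables. The algebra $P$ acts on $\cH$ by left multiplication on $\xi_0$. Let $\Omega=1\in\Lt(P)$.

Applying $\pi$ to the syllables of $g\in G_5$ gives a vector $e_g\in\cH$, and these vectors are orthonormal. Let $\cH_m$ be the closed span of the words for which $n=0$ or $\xi_0\perp E_m$. For $x\in S_5$ and $\xi\in\cH_1$, let $[x,\xi]$ be the vector obtained from $e_x$ by replacing its last syllable with $\xi$. In particular $[1,\xi]=\xi$, and we use this notation for all $\xi\in\cH$. Each map $\xi\mapsto[x,\xi]$ is isometric.

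Decompose every syllable but the last according to $\Lt(P)=E_2\oplus E_2^\perp$, and look for the first one lying in $E_2^\perp$. This gives
\begin{equation}\label{decomp}
\cH=\bigoplus_{x\in S_2}[x,\cH_2].
\end{equation}
Since $\pi(F)\cH_2\subset\cH_1$, for $k\in K$ we can define
\begin{equation}\label{uk}
u_k[x,\xi]=[k\cdot x,\pi(f(k,x))\xi],\qquad x\in S_2,\ \xi\in\cH_2.
\end{equation}

\begin{lemma}\label{unitary}
Formula \eqref{uk} defines a unitary operator on $\cH$, and $u_k^*=u_{k^{-1}}$. The formula remains valid whenever $x\in S_4$ and both $\xi$ and $\pi(f(k,x))\xi$ belong to $\cH_1$.
\end{lemma}

\begin{proof}
The map $u_k$ is isometric on each summand of \eqref{decomp}. We check that distinct summands have orthogonal images. Let $x\ne x'$ be in $S_2$, and write $kx=yf$ and $kx'=y'f'$ as in \eqref{cocycle}. Then $y\ne y'$. Let $\xi\in\cH_2$ and $\eta\in\cH_1$.

The vectors $[y,\pi(f)\xi]$ and $[y',\eta]$ are orthogonal unless, after deleting the last syllables, one of the normal forms of $y,y'$ is an initial part of the other. By symmetry, assume that $y'=yhc$ is such a concatenation, with $h\in F^3$ and $c\in C$. Then
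$$\langle[y,\pi(f)\xi],[y',\eta]\rangle=\langle\xi,[f^{-1}hc,\eta]\rangle.$$
This vanishes if $f^{-1}h\in F^2$. If $f^{-1}h\notin F^2$, then the equality $x'f'^{-1}=x(f^{-1}h)c$ and uniqueness of normal forms show that $f^{-1}h$ is a syllable of $x'$. This contradicts $x'\in S_2$. Hence $u_k$ is an isometry.

Next, let $x\in S_4$ and $f=f(k,x)$, and assume that $\xi,\pi(f)\xi\in\cH_1$. We verify \eqref{uk} in two cases.

Suppose that $x\notin S_2$. Write $x=x'hc$, where $x'\in S_2$, $c\in C$, and $h$ is the first syllable outside $F^2$. Then $[x,\xi]=[x',[hc,\xi]]$ and $[hc,\xi]\in\cH_2$. With $f'=f(k,x')$ we have $f'h\notin F$, so $kx=(k\cdot x')(f'h)c$ is in normal form. Thus $f=1$, and the definition of $u_k$ gives $u_k[x,\xi]=[kx,\xi]$, as required.

Suppose that $x\in S_2$. The space of admissible vectors $\xi$ is the orthogonal sum of $\cH_2$ and the spaces $[hc,\cH_2]$, where $c\in C$, $hc\in S_2$ and $h,fh\notin F$. For $\xi\in\cH_2$ there is nothing to prove. For $\xi=[hc,\eta]$, we have $xhc\in S_2$, and $kxhc=(k\cdot x)(fh)c$ is in normal form. Therefore
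$$u_k[x,\xi]=u_k[xhc,\eta]=[kxhc,\eta]=[k\cdot x,\pi(f)\xi].$$

Finally, $kx=yf$ implies $k^{-1}y=xf^{-1}$. So the extended formula, applied to the right hand side of \eqref{uk}, gives $u_{k^{-1}}u_k=1$. As $K$ is symmetric, this finishes the proof.
\end{proof}

We record two special cases of the extended formula:
\begin{equation}\label{special}
u_k\xi=[k,\xi]\quad(\xi\in\cH_1),\qquad\qquad u_ke_g=e_{kg}\quad(g\in G_4).
\end{equation}

Let $M\subset\mathbb B(\cH)$ be the von Neumann algebra generated by $P$ and $\{u_k\mid k\in K\}$. A \emph{reduced word} is a product $a_0u_{k_1}a_1\cdots u_{k_n}a_n$ with $a_i\in P$ and $a_1,\dots,a_{n-1}\in D$. By \eqref{special},
\begin{equation}\label{wick}
a_0u_{k_1}a_1\cdots u_{k_n}a_n\Omega=a_0k_1a_1\cdots k_na_n.
\end{equation}
Since $P\cap D$ is dense in $D$, the vector $\Omega$ is cyclic for $M$.

\begin{lemma}\label{trace}
The state $\langle\,\cdot\,\Omega,\Omega\rangle$ is a faithful normal trace on $M$ which extends $\tau$. The reduced words span the $*$-algebra generated by $P$ and the $u_k$.
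\end{lemma}

\begin{proof}
Define an anti-unitary involution of $\cH$ by
$$J(\xi_0k_1\xi_1\cdots k_n\xi_n)=\xi_n^*k_n^{-1}\cdots\xi_1^*k_1^{-1}\xi_0^*.$$
We claim that $JMJ$ commutes with $M$. The algebra $JPJ$ acts by right multiplication on the last syllable. It commutes with $P$ and, by \eqref{uk}, with every $u_k$. Conjugating by $J$ shows that $P$ commutes with $v_l=Ju_{l^{-1}}J$, for all $l\in K$.

It remains to show that $u_k$ and $v_l$ commute. The space $\cH$ is spanned by words in which every syllable either belongs to $\pi(F^3)$ or is orthogonal to $E_3$. If all syllables are of the first kind, the word equals $e_g$ for some $g\in G_3$. Then $kg,gl\in G_4$, and \eqref{special} gives
$$u_kv_le_g=e_{kgl}=v_lu_ke_g.$$

Otherwise, let $\xi_i$ and $\xi_j$ be the first and the last syllables of the second kind. By Lemma \ref{unitary}, $u_k$ replaces the part of the word before $\xi_i$ by another word, and multiplies $\xi_i$ on the left by an element of $\pi(F)$. This rule depends only on $k$ and on the part before $\xi_i$, and it is valid as long as $\xi_i\perp E_2$. Symmetrically, $v_l$ replaces the part after $\xi_j$ and multiplies $\xi_j$ on the right by an element of $\pi(F)$. After either operation, both distinguished syllables are still orthogonal to $E_2$, so the other rule applies unchanged. The two operations commute, even when $i=j$, because left and right multiplications on $\Lt(P)$ commute. This proves the claim.

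Since $\Omega$ is cyclic for $JMJ$, it is separating for $M$. For $a\in P\cup\{u_k\mid k\in K\}$, we have $a\Omega=Ja^*J\Omega$. Hence, for all $b\in M$,
$$\langle ba\Omega,\Omega\rangle=\langle b\Omega,JaJ\Omega\rangle=\langle b\Omega,a^*\Omega\rangle=\langle ab\Omega,\Omega\rangle.$$
These elements $a$ generate $M$, so the state is a trace.

Finally, the algebraic span of the vectors in \eqref{wick} is invariant under $P$. It is also invariant under each $u_k$, by \eqref{uk}, because $E_2$ is a finite dimensional subspace of $P$. As $\Omega$ is separating, the last assertion follows.
\end{proof}

\section{Proofs of main results}\label{proofs}

\subsection{Proof of Theorem \ref{filling}}

Let $\Sigma$ and $M$ be as in Subsection \ref{space}. By Lemma \ref{trace}, we may identify $\Lt(M)$ with $\cH$. The two actions of $P$ are then on the first and last syllables, which proves (2).

(1) For $g=h_0k_1h_1\cdots k_nh_n$ in normal form, define
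$$\widetilde\pi(g)=\pi(h_0)u_{k_1}\pi(h_1)\cdots u_{k_n}\pi(h_n).$$
Clearly $\widetilde\pi(hg)=\pi(h)\widetilde\pi(g)$ for $h\in H$. Since $H\cup K$ generates $G$ as a semigroup, it suffices to prove that $\widetilde\pi(kg)=u_k\widetilde\pi(g)$ for $k\in K$.

Split the normal form as $g=xz$, where $x\in S_2$, and either $z\in H$ or the first syllable of $z$ lies outside $F^2$. Write $kx=yf$ as in \eqref{cocycle}. By \eqref{special} and \eqref{wick},
$$u_k\widetilde\pi(x)\Omega=e_{kx}=\widetilde\pi(y)\pi(f)\Omega.$$
As $\Omega$ is separating, $u_k\widetilde\pi(x)=\widetilde\pi(y)\pi(f)$. Now either $fz\in H$ or the first syllable of $fz$ lies outside $F$. So the normal form of $kg=y(fz)$ is obtained by concatenation, and
$$\widetilde\pi(kg)=\widetilde\pi(y)\pi(f)\widetilde\pi(z)=u_k\widetilde\pi(x)\widetilde\pi(z)=u_k\widetilde\pi(g).$$

(3) For inclusions of group von Neumann algebras, asymptotic freeness of this kind is studied in \cite{ACFI26}. We must show that
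$$\tau(y_0x_1y_1\cdots x_ny_n)=0$$
for $n\geq1$, $x_i\in M\ominus P$, $y_0,y_n\in P^{\cU}$ and $y_1,\dots,y_{n-1}\in P^{\cU}\ominus P$. By Lemma \ref{trace} and Kaplansky's density theorem, we may assume that each $x_i$ is a reduced word containing at least one letter $u_k$. Since $P^{\cU}\ominus P$ is a $P$-bimodule, we may also assume that its first and last coefficients equal $1$.

Represent $y_i$ by a bounded sequence $(y_{i,r})_r$ in $P$. For $0<i<n$, this sequence tends weakly to $0$ along $\cU$, so its projection onto the finite dimensional space $E_1$ tends to $0$. Subtracting this projection, we may assume that $y_{i,r}\in D$. Then each $y_{0,r}x_1y_{1,r}\cdots x_ny_{n,r}$ is a reduced word, and it has trace zero by \eqref{wick}.

The last assertion of the theorem follows by taking $\pi$ to be the GNS representation of the given trace. \hfill$\square$

\subsection{Proofs of Theorem \ref{dense} and Corollary \ref{cor}}

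By Lemma \ref{quotient}, the groups $G_i$ have a common Kazhdan quotient $G$ which is normally generated by a hyperbolically embedded subgroup $H\cong\mathbb F_4$. Let $\Sigma$ be given by Theorem \ref{filling}. By Lemma \ref{freedense}, there is a homomorphism $\pi:H\to\U(P)$ with dense image whose trace vanishes on $\Sigma$. Let $M$ and $\widetilde\pi$ be given by Theorem \ref{filling}, and put $\Gamma=\widetilde\pi(G)$.

Then $\Gamma$ is a Kazhdan quotient of every $G_i$, and (3) holds. Since $\pi(H)$ generates $P$, the countable group $\Gamma$ generates $M$. In particular, $M$ is separable.

Let $A\subset P$ be a masa. As $A$ is diffuse, the coarse $P$-bimodule has no nonzero $A$-central vector. Hence $A'\cap M=A'\cap P=A$. So $A$ is a masa of $M$, and the center of $M$ is contained in that of $P$. Thus $M$ is a II$_1$ factor. Being generated by a Kazhdan group, it has property (T); see \cite{CJ85} and \cite[Section 2.2]{CDI22}.

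It remains to prove density. The closure $\cG$ of $\Gamma$ contains $\U(P)$, and hence $\U(A)$. Let $Q$ be the von Neumann algebra associated to $\cG$ by Lemma \ref{lie}. It contains $P$ and is normalized by $\Gamma$. Therefore it contains $\widetilde\pi(ghg^{-1})$ for all $g\in G$ and $h\in H$. Since $H$ normally generates $G$, we get $\Gamma\subset Q$, and so $Q=M$. We conclude that $\cG=\U(M)$.

For Corollary \ref{cor}, note that hyperbolic groups are finitely presented, so there are only countably many of them. Apply Theorem \ref{dense} to the non-elementary ones and to $P=(N*\mathrm L(\mathbb F_2))\overline\otimes R$, where $N$ is the given algebra. \hfill$\square$

\subsection{Proof of Theorem \ref{ec}}

As $P$ is McDuff, the preceding construction applies. Let $N\supset P$ be separable. By existential closedness, we may assume that $P\subset N\subset P^{\cU}$. By Theorem \ref{filling}(3), $M$ and $N$ generate a copy of $M*_PN$ inside $M^{\cU}$. This proves (1).

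For (2), we follow \cite{IT24} and take $N$ to be Shlyakhtenko's $P$-valued semicircular system \cite{Sh99} associated to the symmetric bimodule $\mathcal K\oplus\overline{\mathcal K}$. This is a separable tracial extension of $P$ with $\mathcal K\subset\Lt(N)\ominus\Lt(P)$. By (1),
$$\Lt(M)\otimes_P\mathcal K\otimes_P\Lt(M)\subset\Lt(M*_PN)\subset\Lt(M^{\cU})$$
as $M$-bimodules. The last bimodule is weakly contained in $\Lt(M)$, because the coefficients of an element of $M^{\cU}$ are limits of the coefficients of a representing sequence. \hfill$\square$

\begin{thebibliography}{BBFS19}

\bibitem[ACFI26]{ACFI26} J. F. Ariza Mej\'ia, I. Chifan, A. Fern\'andez Quero and A. Ioana, \emph{Amenable absorption in von Neumann algebras of hyperbolic groups}, arXiv:2606.10105.

\bibitem[BBFS19]{BBFS19} M. Bestvina, K. Bromberg, K. Fujiwara and A. Sisto, \emph{Acylindrical actions on projection complexes}, Enseign. Math. \textbf{65} (2019).

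\bibitem[Bo12]{Bo12} B. H. Bowditch, \emph{Relatively hyperbolic groups}, Internat. J. Algebra Comput. \textbf{22} (2012).

\bibitem[CDI22]{CDI22} I. Chifan, D. Drimbe and A. Ioana, \emph{Embedding universality for II$_1$ factors with property (T)}, arXiv:2205.07442.

\bibitem[CIOS23]{CIOS23} I. Chifan, A. Ioana, D. Osin and B. Sun, \emph{Wreath-like products of groups and their von Neumann algebras I: W$^*$-superrigidity}, Ann. of Math. (2) \textbf{198} (2023).

\bibitem[CJ85]{CJ85} A. Connes and V. Jones, \emph{Property T for von Neumann algebras}, Bull. London Math. Soc. \textbf{17} (1985).

\bibitem[DGO17]{DGO17} F. Dahmani, V. Guirardel and D. Osin, \emph{Hyperbolically embedded subgroups and rotating families in groups acting on hyperbolic spaces}, Mem. Amer. Math. Soc. \textbf{245} (2017).

\bibitem[GP98]{GP98} L. Ge and S. Popa, \emph{On some decomposition properties for factors of type II$_1$}, Duke Math. J. \textbf{94} (1998).

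\bibitem[Gl98]{Gl98} E. Glasner, \emph{On minimal actions of Polish groups}, Topology Appl. \textbf{85} (1998).

\bibitem[GM08]{GM08} D. Groves and J. F. Manning, \emph{Dehn filling in relatively hyperbolic groups}, Israel J. Math. \textbf{168} (2008).

\bibitem[Hu16]{Hu16} M. Hull, \emph{Small cancellation in acylindrically hyperbolic groups}, Groups Geom. Dyn. \textbf{10} (2016).

\bibitem[HO13]{HO13} M. Hull and D. Osin, \emph{Induced quasicocycles on groups with hyperbolically embedded subgroups}, Algebr. Geom. Topol. \textbf{13} (2013).

\bibitem[IT24]{IT24} A. Ioana and H. Tan, \emph{Existential closedness and the structure of bimodules of II$_1$ factors}, J. Funct. Anal. \textbf{286} (2024).

\bibitem[Ma80]{Ma80} G. A. Margulis, \emph{Some remarks on invariant means}, Monatsh. Math. \textbf{90} (1980).

\bibitem[MO19]{MO19} A. Minasyan and D. Osin, \emph{Acylindrically hyperbolic groups with exotic properties}, J. Algebra \textbf{522} (2019).

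\bibitem[OAI26]{OAI26} OpenAI, \emph{Relative generation and the generator problem for finite factors}, preprint, September 2026.

\bibitem[Os07]{Os07} D. Osin, \emph{Peripheral fillings of relatively hyperbolic groups}, Invent. Math. \textbf{167} (2007).

\bibitem[Os16]{Os16} D. Osin, \emph{Acylindrically hyperbolic groups}, Trans. Amer. Math. Soc. \textbf{368} (2016).

\bibitem[Sh99]{Sh99} D. Shlyakhtenko, \emph{$A$-valued semicircular systems}, J. Funct. Anal. \textbf{166} (1999).

\bibitem[Su81]{Su81} D. Sullivan, \emph{For $n>3$ there is only one finitely additive rotationally invariant measure on the $n$-sphere defined on all Lebesgue measurable subsets}, Bull. Amer. Math. Soc. \textbf{4} (1981).

\end{thebibliography}

\end{document}
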